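\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}

\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}\newcommand{\EE}{\mathbb E}\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}\newcommand{\Mb}{\overline M}
\newcommand{\fT}{\mathfrak T}\newcommand{\fB}{\mathfrak B}\newcommand{\fM}{\mathfrak M}
\newcommand{\fs}{\mathfrak s}\newcommand{\fo}{\mathfrak o}
\newcommand{\vir}{\mathrm{vir}}\newcommand{\eu}{\mathrm{eu}}\newcommand{\ev}{\mathrm{ev}}

\newtheorem{theo}{Theorem}
\newtheorem*{theon}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\title{Counting real curves of any genus on real $K3$ surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Real Gromov--Witten invariants, $K3$ surfaces, Katz--Klemm--Vafa formula, Gopakumar--Vafa invariants, quasimodular forms}

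\begin{abstract}
We compute the real Gromov--Witten invariants of one-parameter families of real $K3$ surfaces, for every genus, every curve class and every real structure. The answer is a real form of the Katz--Klemm--Vafa formula. The associated Gopakumar--Vafa numbers are the coefficients of an explicit infinite product. They depend only on the genus, the square of the class and the Euler characteristic of the real locus.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $(X,c)$ be a real $K3$ surface, that is, a complex $K3$ surface with an anti-holomorphic involution, and let $d\in H_2(X,\Z)$ be a non-zero class with $c_*d=-d$. Write $d^2=2h(d)-2$ and let $e$ be the Euler characteristic of the real locus $\R X$. Curves in the class $d$ disappear under a generic deformation of $X$, so the invariants of Welschinger \cite{wel} vanish. Kharlamov and R\u asdeaconu \cite{kr} nevertheless found a real Yau--Zaslow formula. If $d$ is a primitive polarization and $X$ is generic, the number of real rational curves in the class $d$, counted with Welschinger's signs, is the coefficient of $q^{h(d)}$ in
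\begin{equation}\label{KR}
\prod_{r\ge1}(1+q^r)^{-e}(1-q^{2r})^{-(12-e/2)}.
\end{equation}
Cr\'etois \cite{cre} recovered this number, up to sign, as a Gromov--Witten invariant of a one-parameter family of surfaces, and suggested that the same point of view should apply to non-primitive classes.

Over $\C$, the Yau--Zaslow formula is the first case of a much larger statement. The total space $Y$ of a small one-parameter deformation of $X$ is a Calabi--Yau threefold, and its invariants in the class $d$ are given in all genera by the formula of Katz, Klemm and Vafa \cite{kkv}. This was proved in genus $0$ by Klemm, Maulik, Pandharipande and Scheidegger \cite{kmps}, for primitive classes by Maulik, Pandharipande and Thomas \cite{mpt}, and in general by Pandharipande and Thomas \cite{pt}. Real Gromov--Witten invariants of threefolds were defined in all genera by Georgieva and Zinger \cite{gz}. Georgieva and Ionel \cite{gi} computed them for local curves, which covers the multiples of a smooth rational curve of $X$. We know of no computation of these invariants in positive genus when $d^2\ge0$.

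In this article we determine all of them. Let $N_g(X,d)\in\Q$ be the virtual number of real stable maps of genus $g$ and class $d$ to a real family $Y$ in which $d$ does not remain of type $(1,1)$ to first order. The signs are normalized in \S\S\ref{k3} and \ref{main}. We prove the following (see Theorem \ref{th}).

\begin{theon}
Define integers $n_{g,h}(e)$ by
\[
\sum_{g,h}n_{g,h}(e)\,v^gq^h=\prod_{r\ge1}\frac1{(1+q^r)^{e}\,(1-q^{2r})^{10-e/2}\,\big((1-q^{2r})^2+v^2q^{2r}\big)} .
\]
Then, for every real $K3$ surface and every class $d$, primitive or not,
\[
\sum_{g\ge0}N_g(X,d)\,u^{g-1}=\sum_{\substack{k\mid d\\ k\ \mathrm{odd}}}\frac1k\sum_{g\ge0}n_{g,h(d/k)}(e)\Big(2\sin\frac{ku}2\Big)^{g-1}.
\]
\end{theon}

The second identity has the shape of the real Gopakumar--Vafa formula of Walcher \cite{wal} and of \cite{gi}. So the real Gopakumar--Vafa invariants of a $K3$ surface are integers, vanish for $g>h(d)$, do not depend on the divisibility of $d$, and depend on the real structure only through $e$. For $g=0$ and $d$ primitive we find \eqref{KR}, which is not used in the proof.

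The proof has three parts. First, we show that when $X$ passes through a nodal surface, the generating series is multiplied by a theta function. This is an analogue, in every genus, of Brugall\'e's surgery formula for Welschinger invariants \cite{bru}. Together with some lattice theory, it reduces the problem to surfaces without real points. Second, we degenerate such a surface along two conjugate elliptic curves, as is done for target curves in \cite{gi2}. This expresses its real invariants through complex invariants of a rational elliptic surface, which are quasimodular by a theorem of Oberdieck and Pixton \cite{op}. Third, a minimal counterexample to the theorem would give a non-zero quasimodular form of level one which is a series in $q^m$ for some $m>1$, and no such form exists. The idea of using modularity to reach non-primitive classes comes from the work of Bae and B\"ulles \cite{bb} and of Oberdieck \cite{obe} on complex surfaces.

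We use the orientations of \cite{gz}, but we construct virtual classes by deformation to the normal cone, as in the algebraic theory. We do not address the comparison of these classes with those defined by Kuranishi structures.

\section{Definition of the count}

\subsection{Virtual classes of real loci}

All stacks are complex analytic. A real stack is a stack $M$ with an anti-holomorphic involution. Morphisms, bundles and obstruction theories on real stacks are required to be compatible with the involutions. The real locus $\R M$ is the topological stack of objects of $M$ equipped with a real structure. If $U\to M$ is a smooth atlas, the real points of $U\times_M\overline U$ form an atlas of $\R M$. For a real line bundle $\mathcal L$, we write $H_k(\R M;\mathcal L)$ for rational Borel--Moore homology twisted by the orientations of $\R\mathcal L$, and we call these the orientations of $\mathcal L$. The twisted Euler class of the real part of a vector bundle $\mathcal F$ is denoted by $\eu(\R\mathcal F)$.

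Let $\phi:M\to Z$ be a real morphism of Deligne--Mumford type with a perfect obstruction theory \cite{bf}, and let $T_\phi$ be its virtual tangent complex, of rank $n$. Let $\mathfrak D\to\C$ be the deformation to the normal cone. Its general fiber is $Z$, and its fiber over $0$ is a cone in the vector bundle stack $\mathfrak E=h^1/h^0(T_\phi)$. Consider the part of $\R\mathfrak D$ lying over $[0,\infty)$. Its boundary map, followed by the Thom isomorphism, gives
\begin{multline*}
\phi^!:H_k(\R Z;\mathcal L)=H_{k+1}(\R Z\times(0,\infty);\mathcal L)\\
\longrightarrow H_k(\R\mathfrak E;\mathcal L)\cong H_{k+n}(\R M;\mathcal L\otimes\det T_\phi).
\end{multline*}
We keep this notation after a base change, and put $[\R M]^\vir=\phi^![\R Z]$ when $Z$ is smooth. This is the construction of \cite{khan} and \cite[Appendix A]{par}, applied to real points. If $M$ is the zero set of a real section of a vector bundle on $Z$, we get the localized Euler class of the restriction of this section to $\R Z$.

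\begin{prop}\label{formal}
The following hold, up to signs which depend only on ranks and degrees.
\begin{enumerate}
\item[(i)] The map $\phi^!$ commutes with finite pushforward on the base, and with cap product by cohomology classes, with or without supports, coming from the base.
\item[(ii)] Virtual pullbacks for a compatible triple of obstruction theories compose. For a smooth morphism or an embedding of smooth stacks, $\phi^!$ is the usual Gysin map.
\item[(iii)] If two obstruction theories on $\phi$ are related by a triangle $T'\to T\to\mathcal F[-1]$, with $\mathcal F$ a vector bundle, then $\phi^!_T=\eu(\R\mathcal F)\cap\phi^!_{T'}$.
\item[(iv)] If the involution exchanges the factors of $M\times\overline M$, the virtual class of $\R(M\times\overline M\times M')=M\times\R M'$ is $[M]^\vir\times[\R M']^\vir$, where the first factor is the complex virtual class.
\end{enumerate}
\end{prop}

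\begin{proof}
A finite base change induces a finite map of deformation spaces, and boundary maps commute with proper pushforward and cap products. This gives (i).

For (ii), the double deformation space used in \cite{kkp,man,khan} is canonical, hence real. Its two iterated boundary maps over the quadrant $[0,\infty)^2$ agree up to sign. This replaces the rational equivalence of cones in these references, and the rest of their argument uses only (i) and homotopy invariance. The second assertion is the usual description of Gysin maps by deformation to the normal bundle.

In (iii), the cone lies in $h^1/h^0(T')$, which is the kernel of a surjection $h^1/h^0(T)\to\mathcal F$.

In (iv), the factor $M'$ splits off by (ii). The deformation space of $M\times\overline M$ is closed in $\mathfrak D\times_\C\overline{\mathfrak D}$. The real points of the latter over $[0,\infty)$ are the complex points of $\mathfrak D$ over this ray, and the boundary map along a ray is the complex specialization map.
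\end{proof}

By (i), virtual counts are constant in a proper family over a connected manifold, provided the orientations are continuous. Indeed, the class to be counted pushes forward to a multiple of the fundamental class of the base, and the multiplicity is the count in any fiber.

\subsection{Moduli space of real stable maps}\label{orient}

Let $Y$ be a complex threefold with a real structure and a nowhere vanishing real holomorphic $3$-form $\Omega$. This form orients $\R Y$, and we choose a spin structure $\fs$ on $\R Y$. Let $\Mb_g(Y,d)$ be the stack of connected stable maps $f:C\to Y$ of genus $g$ and class $d$. Its virtual tangent complex over the stack $\fM_g$ of prestable curves is $R\Gamma(C,f^*TY)$. Its real locus contains the real maps of all topological types. We write $\EE$ for the Hodge bundle.

Let us recall the orientation of \cite{gz}. For a real map $f$, the structure $\fs$ trivializes $f^*T\R Y$ over the graph $\R C$. Since $SL_3(\C)$ is $2$-connected, this extends to a real trivialization of $f^*TY$ compatible with $\Omega$, unique up to homotopy. Deforming the Cauchy--Riemann operator to the trivial one identifies the orientations of $\det R\Gamma(C,f^*TY)$ with those of $(\det R\Gamma(C,\OO))^{3}=(\det\EE)^{3}$, continuously in families \cite[\S\S5, 6]{gz}. In the same way, when $\R C=\emptyset$, the line $\det R\Gamma(C,\mathcal V)$ is canonically oriented for any real bundle $\mathcal V$ of rank $2$ with trivialized determinant.

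By Mumford's formula $K_{\fM_g}=13\lambda-2\delta$, the line bundle $\det T\fM_g\otimes\det\EE$ is a square, so it has a distinguished orientation over $\R\fM_g$. Let $\fo_g$ be this orientation or its opposite; the choice is made once for each $g$. When $\Mb_g(Y,d)$ is compact, we obtain a rational number $\deg[\R\Mb_g(Y,d)]^\vir$. We need two sign rules.
\begin{enumerate}
\item[(a)] Replacing $\Omega$ by $-\Omega$, and $\fs$ by its image under $-\mathrm{id}$, negates the trivialization. This multiplies the orientation by $(-1)^{3\chi(\OO_C)}=(-1)^{g-1}$.
\item[(b)] Twisting $\fs$ by $\mu\in H^1(\R Y,\Z/2)$ multiplies the orientation by $(-1)^{\mu(f_*[\R C])}$ (see \cite{cre0}).
\end{enumerate}

If $Y$ is a smooth family of surfaces over a disc $\Delta$, then $\Mb_g(Y,d)$ is also the stack $\Mb_g(Y/\Delta,d)$ of maps to the fibers. As in \cite{mp}, the two obstruction theories differ by $H^1(C,\OO)\otimes T\Delta=\EE^\vee$. Proposition \ref{formal}(iii) gives
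\begin{equation}\label{excess}
[\R\Mb_g(Y,d)]^\vir=\eu(\R\EE^\vee)\cap[\R\Mb_g(Y/\Delta,d)]^\vir .
\end{equation}

\subsection{$K3$ surfaces}\label{k3}

Let $(X,c)$ be a real $K3$ surface. We identify $L=H_2(X,\Z)$ with $H^2(X,\Z)$, write $c$ for $c_*$, and let $L^\pm$ be the eigenlattices of $c$. A root is a vector $S$ of square $-2$, and $\rho_S$ is the associated reflection. Root lattices are negative definite and $U$ is the hyperbolic plane.

Let $d\in L^-$ be of type $(1,1)$ and positive on some K\"ahler class. Take a real deformation $Y\to\Delta$ of $X$, with a real coordinate $t$ and a real family of holomorphic symplectic forms $\sigma_t$. The period
\[
p_d(t)=\frac1i\int_d\sigma_t
\]
is real for real $t$. We call $Y$ a \emph{test family} if $p_d$ has a simple zero at $0$ and no other zero. All curves of class $d$ then lie in $X$, so $\Mb_g(Y,d)$ is compact. Put $\Omega=\sigma_t\wedge dt$, and let $\varepsilon$ be the sign of $p_d'(0)$.

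If $\R X\neq\emptyset$, then $H^2_{\Z/2}(X,\Z(1))=L^-$ because $H^1(X,\Z)=0$. So $d$ is the Chern class of a unique topological line bundle with real structure. Let $d_\R\in H_1(\R X,\Z/2)$ be dual to the first Stiefel--Whitney class of its real part. It is additive in $d$, and equals $f_*[\R C]$ for every real stable map of class $d$. The structure $\fs$ defines a quadratic form $\kappa_\fs$ on $H_1(\R X,\Z/2)$ \cite{joh}. It vanishes on a circle of $\R X$ which bounds an embedded disc of $\R Y$ meeting $\R X$ transversally and only along this circle. It does not depend on the orientation, and $\kappa_{\fs+\mu}=\kappa_\fs+\mu$. If $\R X=\emptyset$ we put $\kappa_\fs(d_\R)=0$.

\begin{definition}
$N_g(X,d)=\varepsilon\,(-1)^{h(d)+\kappa_\fs(d_\R)}\deg[\R\Mb_g(Y,d)]^\vir$.
\end{definition}

By a \emph{pair} $(c,d)$ we mean an involution $c$ of the $K3$ lattice whose fixed lattice has signature $(1,r-1)$ for some $r$, together with a non-zero vector $d\in L^-$. We put $e(c)=2r-20$. By the Lefschetz formula this is the Euler characteristic of $\R X$.

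\begin{prop}\label{lattice}
The number $N_g(X,d)$ vanishes for odd $g$. Every pair comes from some $(X,d)$ as above, and $N_g(X,d)$ depends only on the isomorphism class of the pair.
\end{prop}

\begin{proof}
The twisted Euler class of a bundle of odd rank is $2$-torsion, so the first claim follows from \eqref{excess}. Let $g$ be even. By the rules (a) and (b), $N_g$ does not depend on $\sigma$, $t$ or $\fs$. The Kuranishi space of $X$ has real coordinates of the form $(p_d,y)$, in which test families are graphs $y=y(p_d)$. They can be joined linearly, and the moduli spaces remain compact by Gromov's theorem. So $N_g$ does not depend on $Y$, and is unchanged by small real deformations of $X$ which keep $d$ of type $(1,1)$.

Write $\sigma=\omega_++i\omega_-$ with $\omega_\pm\in L^\pm\otimes\R$, and take a K\"ahler class $\omega\in L^-\otimes\R$ with $\omega\cdot d>0$. Let $P$ be the oriented plane with basis $(\omega,\omega_-)$. Then $\omega$ is a positive multiple of the projection of $d$ to $P$. Conversely, take a positive vector $\omega_+\in L^+\otimes\R$ and an oriented positive plane $P\subset L^-\otimes\R$ not orthogonal to $d$, such that no root is orthogonal to both. By the Torelli theorem and the surjectivity of the period map (see \cite{dik}), they come from a unique marked real $K3$ surface.

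Thus $N_g$ is a locally constant function on the non-empty space of such $(\omega_+,P)$. The Grassmannian of unoriented positive planes is connected. The excluded loci are locally finite and have codimension at least $2$, except for the walls $\omega_+\cdot S=0$ with $S$ a root of $L^+$. The reflections in these roots, together with $-c$, preserve the pair and permute the chambers transitively. Finally, reversing both $\omega_+$ and the orientation of $P$ only replaces $\sigma$ by $-\sigma$. So $N_g$ is constant.
\end{proof}

From now on $g$ is even, and we write $N_g(c,d)$ for $N_g(X,d)$. We say that $c$ is \emph{free} if $\R X=\emptyset$. By \cite{nik}, this happens exactly when $L^+\cong U(2)\oplus E_8(2)$, and then $L^-\cong U\oplus U(2)\oplus E_8(2)$.

\begin{lemma}\label{vanish}
We have $N_g(c,d)=0$ in the following two cases:
\begin{enumerate}
\item[(i)] $d$ is a multiple of a primitive vector of square less than $-2$;
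\item[(ii)] $c$ is free and $d^2/2$ is even.
\end{enumerate}
\end{lemma}

\begin{proof}
In case (i), take $\omega_+$ and $\omega_-\in d^\perp$ very general. Then $\mathrm{Pic}(X)=\Q d\cap L$, and $X$ contains no curve.

In case (ii), let $f:C\to X$ be a real stable map and let $D$ be the divisor $f_*[C]$. In the Grothendieck group of real coherent sheaves supported on $D$, the classes of $Rf_*\OO_C$ and $\OO_D$ differ by sheaves of finite length. These have even length since $\R X=\emptyset$. Hence $1-g\equiv\chi(\OO_D)=-d^2/2$ modulo $2$, so there is no such map of even genus.
\end{proof}

\subsection{Main result}\label{main}

Define rational numbers $\Phi_{g,h}(e)$, equal to zero for $h<0$, by
\begin{multline*}
\Phi_e(u,q)=\sum_{g,h}\Phi_{g,h}(e)\,u^{g-1}q^h\\
=\frac1{2\sin(u/2)}\prod_{r\ge1}\frac1{(1+q^r)^e(1-q^{2r})^{10-e/2}(1-2q^{2r}\cos u+q^{4r})}.
\end{multline*}

\begin{theo}\label{th}
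Let $g$ be even. For one of the two choices of $\fo_g$, every pair $(c,d)$ satisfies
\begin{equation}\label{formula}
N_g(c,d)=\sum_{k\mid d,\ k\ \mathrm{odd}}k^{g-2}\,\Phi_{g,h(d/k)}\big(e(c)\big).
\end{equation}
\end{theo}

Since $\Phi_{g,0}>0$, the choice in question is the one which makes $N_g$ positive on the class of a smooth rational curve. The statement in the introduction follows by putting $v=2\sin(u/2)$, both sides being zero in odd genus.

\section{Proof of the formula}

\subsection{Change of real structure}

\subsubsection{Crossing a nodal surface}

Let $(c,d)$ be a pair and $S\in L^-$ a root orthogonal to $d$. Put $c^S=c\circ\rho_S$. Then $(c^S,d)$ is a pair and $e(c^S)=e(c)+2$.

\begin{prop}\label{wall}
We have $N_g(c^S,d)=\sum_{j\in\Z}(-1)^jN_g(c,d+jS)$, and the sum is finite.
\end{prop}

\begin{proof}
We apply deformation invariance to a family of smooth threefolds, each containing one nodal $K3$ surface.

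\emph{The threefolds.} Take a very general positive vector $\omega_+\in L^+\otimes\R$ and a very general positive plane $P\subset(L^-\cap S^\perp)\otimes\R$. The only vectors of $L$ orthogonal to both are the multiples of $S$. Let $\omega_0\ne0$ be the projection of $d$ to $P$, and let $\omega_-\in P$ be orthogonal to $\omega_0$, with $\omega_-^2=\omega_+^2$. Let $(X,c)$ be the real surface with period $\omega_++i\omega_-$ on which $\omega_0-\epsilon S$ is K\"ahler for small $\epsilon>0$. The class $S$ is effective and its components are orthogonal to $\omega_0$, so it is a smooth rational curve.

Let $X_{z,\zeta}$ be the small deformation of $X$ with period
\[
\sigma=\lambda\,\omega_++i\Big(\omega_-+\frac{z}{\omega_0^2}\,\omega_0-\frac\zeta2\,S\Big),
\]
where $\lambda=\lambda(z,\zeta^2)$ is close to $1$ and is determined by $\sigma^2=0$. Thus $p_d=z$ and $p_S=\zeta$. Contracting $S$ along $\zeta=0$ gives the pullback, under $w=\zeta^2$, of a real family $\overline\X$ with parameters $(z,w)$, and the resulting isomorphism $X_{z,\zeta}\cong X_{z,-\zeta}$ acts by $\rho_S$ for $\zeta\neq0$ \cite{br}. Near the node, $\overline\X$ has real coordinates $(x_1,x_2,x_3,z)$ in which $w$ is a non-degenerate quadratic form in $x$. A real fiber has involution $c$ if $w>0$, and $c^S$ if $w<0$.

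Let $Y_\delta$ be the restriction of $\overline\X$ to the disc $(z,w)=(t,t+\delta)$, where $\delta$ is real and much smaller than the radius of the disc. These form a smooth family of real threefolds, on which $\Omega=\sigma\wedge dt$ is holomorphic and nowhere zero. Choose spin structures $\fs$ on $\R Y_\delta$ continuously in $\delta$. We count real stable maps whose class in $H_2(Y_\delta,\Z)=L/\Z S$ is that of $d$.

\emph{Compactness.} Choose K\"ahler forms on the $X_{z,\zeta}$ which vary continuously. Their classes are positive on $d$ and $S$. For one of the two signs of $\zeta$, a curve as above lifts to a curve of class $d-jS$ with $j\ge0$; when $\zeta=0$, take the strict transform. The area of this lift is positive and at most that of $d$. So $j$ and the area are bounded. Moreover $t=j\zeta$, hence
\[
t^2=j^2(t+\delta).
\]
For each $j\ge0$ this equation has one solution $t_j$ in the disc. It is real, and $|t_j|\le2|\delta|$. By Gromov's theorem the moduli spaces form a proper family, so the count does not depend on $\delta$.

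\emph{The contributions.} Let $\delta\ne0$. The points $t_j$ are distinct and their fibers are smooth. Near $t_0=0$ we have a test family for $d$ with $\varepsilon=1$. Its involution is $c$ if $\delta>0$ and $c^S$ if $\delta<0$. For $j\ge1$ we have $w=t_j^2/j^2>0$, so the involution is $c$. With the marking given by $\zeta=-t_j/j$, the class is $d+jS$, which is positive on a K\"ahler class. Its period $t+j\zeta$ has derivative $1-j^2/(2t_j)$ at $t_j$. Since $t_j$ is small and has the sign of $-\delta$, we get a test family whose sign $\varepsilon$ is that of $\delta$.

We claim that $\kappa_\fs$ takes the same value in all these contributions. If $\R X=\emptyset$, the real loci of the smooth fibers are empty or spheres, and there is nothing to prove. Otherwise, the line bundle with real structure associated with $d$ is trivial on $S$, so it descends to the nodal surface and extends to $\overline\X$. Hence $d_\R$ is represented in all real fibers by an isotopy of curves which avoid a neighborhood of the node, and $\kappa_\fs(d_\R)$ is constant. For $w>0$, the class $S_\R$ is zero or is the waist circle of a small hyperboloid near the node. This circle bounds a disc in $\R Y_\delta$ and is disjoint from the previous curves. So $\kappa_\fs(d_\R+jS_\R)=\kappa_\fs(d_\R)$, as claimed.

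Finally, $h(d+jS)=h(d)-j^2$. Equating the counts for $\delta>0$ and $\delta<0$ gives
\[
N_g(c,d)+\sum_{j\ge1}(-1)^jN_g(c,d+jS)=N_g(c^S,d)-\sum_{j\ge1}(-1)^jN_g(c,d+jS).
\]
The pairs $(c,d\pm jS)$ are exchanged by $\rho_S$, and the result follows.
\end{proof}

\subsubsection{Connectedness}

Say that two pairs are \emph{related} if they are joined by a chain of isomorphisms and of moves $(c,d)\leftrightarrow(c^S,d)$ as above.

\begin{lemma}\label{connect}
Fix $n\in\Z$ and consider the pairs with $d$ primitive and $d^2=2n$. Each of them is related to a pair whose involution is free. If $n$ is odd, they are all related to each other.
\end{lemma}

\begin{proof}
We first show that all the pairs with $L^+=\Z H$, $H^2=2$, are related. Here $L^-=U^2\oplus E_8^2\oplus\Z J$, with $J^2=-2$ and $J\equiv H$ modulo $2L$, and every isometry of $L^-$ extends to $L$. By Eichler's criterion \cite[Proposition 3.3]{ghs}, the pair is determined by $n$ and by whether $d\equiv H$ modulo $2L$. If this congruence holds, we may assume that $d\in U\oplus\Z J$. Take three orthogonal roots $S_1,S_2,S_3$ in a summand $E_8$, and put
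\[
H'=2H-S_1-S_2-S_3,\qquad S'_a=H-S_1-S_2-S_3+S_a .
\]
Then $H',S'_1,S'_2,S'_3$ are orthogonal, have squares $2,-2,-2,-2$, and span the same lattice as $H,S_1,S_2,S_3$. Six moves therefore lead to the pair with fixed lattice $\Z H'$. Since $H'\not\equiv H$ modulo $2L$, it is of the other kind.

Now take any pair. A root of $L^+$ is orthogonal to $d$, so it gives a move which lowers the rank of $L^+$. We may therefore assume that $L^+$ has no root. By Nikulin's classification \cite{nik}, $L^+$ is then $\langle2\rangle$, or $M(2)$ with $M=U$ or $M=U\oplus E_8$. In the last two cases, suppose that
\begin{equation}\label{root}
\text{some root $S\in L^-$ is orthogonal to $d$.}
\end{equation}
The fixed lattice of $c^S$ then contains $(M\oplus\langle-1\rangle)(2)\cong\langle2\rangle\oplus\langle-2\rangle^{r}$ with finite index, where $r$ is the rank of $M$. So $r$ further moves lead to the case treated first.

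If $M=U$, then $L^-\cong U^2\oplus E_8\oplus D_8$. View $U^2$ as the lattice of integral $2\times2$ matrices with the form $2\det$. By the Smith normal form we can make $d$ orthogonal to one copy of $U$, so \eqref{root} holds.

If $c$ is free and $n$ is odd, view $U\oplus U(2)$ as the sublattice of matrices with even lower left entry. The component of $d$ in it has odd determinant. Under the left and right actions of $\Gamma_0(2)$, it is equivalent to $\mathrm{diag}(a,ab)$ with $b$ odd \cite[\S3.3]{shi}. It is then orthogonal to the root $\left(\begin{smallmatrix}1&(1-b)/2\\2&-b\end{smallmatrix}\right)$, so \eqref{root} holds. A free pair exists, with $d\in U$, and the lemma follows for odd $n$.

For even $n$, it remains to exhibit one free pair satisfying \eqref{root}. Take $d=(1,n/2)\in U(2)$ and $S\in U$.
\end{proof}

\subsection{Surfaces without real points}

\subsubsection{The rational elliptic surface}

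Let $R\to\PP^1$ be a rational elliptic surface $y^2=x^3+a_4(t_1)x+a_6(t_1)$ with twelve nodal fibers. We choose it so that $a_4(0)$ and $a_6(0)$ are real and the fiber $E$ over $0$ is smooth. Let $i\varpi$, with $\varpi>0$, generate the purely imaginary periods of $dx/y$ on $E$. On all the elliptic surfaces below, $B$ denotes the zero section and $F$ the class of a fiber.

Put $q=\exp(\pi i\tau)$, so that $\eta^{12}=q\prod(1-q^{2r})^{12}$. Let $G_{2j}(\tau)$ be the Eisenstein series of weight $2j$ with constant term $1$. For a partition $\mu$ of $k>0$ with $\ell$ parts and a class $\Theta\in H^*(E^\ell,\Q)$, define a series of complex relative invariants by
\[
\langle\mu,\Theta\rangle_{g'}=\sum_{\beta\cdot F=k}q^{\beta\cdot(2B+F)}\int_{[\Mb_{g'}(R/E,\beta,\mu)]^\vir}c_{g'}(\EE^\vee)\,\ev^*\Theta .
\]
We use two known results:
\begin{gather}
\langle\mu,\Theta\rangle_{g'}\in\eta^{-12k}\,\C[G_2,G_4,G_6],\label{OP}\\
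\sum_{g'\ge0}\langle(1),1\rangle_{g'}\,u^{2g'-1}=G_4\,q^{-1}\Phi_0(u,q).\label{MPT}
\end{gather}
The first is \cite[Theorem 3 and \S5.6]{op}, for the tautological class $c_{g'}(\EE^\vee)$ and with the elliptic variables set to zero. For the second, consider the part of the left side which comes from the classes $B+jF$. By \cite[Theorem 1 and \S4]{mpt}, its square is the primitive Katz--Klemm--Vafa series, which is $q^{-2}\Phi_0^2$ in our variables. Its leading term is $q^{-1}u^{-1}$. The other classes are the translates of these by the Mordell--Weil lattice, whose theta series is $G_4$. We also have (see \cite[Corollary 2]{mpt})
\begin{equation}\label{weight}
q^{-1}\Phi_0(u,q)=\frac1{u\,\eta^{12}}\exp\Big(\sum_{j\ge1}r_jG_{2j}u^{2j}\Big),\qquad r_j\in\Q .
\end{equation}

\subsubsection{A degenerating family}

Let $\mathcal P\to\Delta^2$ be the family of curves in $(\PP^1)^3$ given by $t_1t=s_1$ and $t_2=-s_2t$. Over it, consider the Weierstrass family
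\[
y^2=x^3+\big(a_4(t_1)+\overline a_4(t_2)-a_4(0)\big)x+\big(a_6(t_1)+\overline a_6(t_2)-a_6(0)\big).
\]
For $\Delta$ small, its total space is smooth and its fibers with $s_1s_2\ne0$ are elliptic $K3$ surfaces. The central fiber is $R\cup_E(E\times\PP^1)\cup_E\overline R$. The involution
\[
(x,y,t_1,t,t_2,s_1,s_2)\mapsto(\bar x,\bar y,\bar t_2,-1/\bar t,\bar t_1,\bar s_2,\bar s_1)
\]
has no fixed point. The form $\sigma=i\frac{dt}t\wedge\frac{dx}y$ is real and trivializes the determinant of the relative logarithmic tangent bundle $T^{\log}$.

Let $\xi$ be the vertical vector field dual to $dx/y$ over $1/2<|t|<2$. For $z\in\C$, reglue the open sets $|t|<2$ and $|t|>1/2$ by the translation $\exp(iz\xi)$, which preserves $\sigma$. We get a real family $\X\to\C\times\Delta^2$, the involution acting by $z\mapsto\bar z$. We write $X_{z,s}$ for its fiber over $(z,s,\bar s)$. The surface $X_{z,0}$ is periodic in $z$ with period $\varpi$.

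Take a smooth function $\chi(|t|)$, equal to $0$ for $|t|\le2/3$ and to $1$ for $|t|\ge3/2$. The diffeomorphisms $\exp(-iz\chi\xi)$ trivialize the family in the direction of $z$. We use them to transport $B$ and all homology classes. They pull $\sigma$ back to $\sigma+z\frac{dt}t\wedge d\chi$. Fix a small $s>0$, and let $c_0$ be the free involution on $L=H_2(X_{0,s},\Z)$. Changing the sign of $\sigma$ if necessary, we obtain
\begin{equation}\label{period}
p_d(z)=p_d(0)+2\pi(d\cdot F)\,z .
\end{equation}

The tori swept out by cycles of the fibers over $|t|=1$ form a primitive isotropic sublattice $V\cong H_1(E,\Z)$ of $L$. Put $W=B+F$. Since $X_{0,s}$ is the fiber sum of $R$ and $\overline R$, we have $V^\perp=\langle W,F\rangle\oplus E_8\oplus c_0(E_8)\oplus V$, where $\langle W,F\rangle\cong U$. Hence
\[
L^-\cap V^\perp=\langle W,F\rangle\oplus E_8(2)\oplus\Z\alpha ,
\]
where $\alpha\in V$ corresponds to the period $i\varpi$. This sublattice is primitive in $L$. We have $p_\alpha=\pm2\pi\varpi_s$, where $\varpi_s\to\varpi$ as $s\to0$.

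For odd $m\ge1$, define
\[
A_{g,m}=\sum_{n\in\Z}\ \sum_{\gamma\in E_8(2)}\ \sum_{j\in\Z/m}N_g(c_0,\,mW+nF+\gamma+j\alpha)\,q^n .
\]
The summand depends only on $j$ modulo $m$, because the isometry $x\mapsto x+(x\cdot F)\alpha-(x\cdot\alpha)F$ commutes with $c_0$. By Lemma \ref{vanish}(i) it vanishes unless $2mn+\gamma^2\ge-2m^2$, so $A_{g,m}$ is a Laurent series.

\subsubsection{The splitting formula}

\begin{prop}\label{degen}
The series $A_{g,m}$ is a finite linear combination, with rational coefficients, of products $\prod_a\langle\mu_a,\Theta_a\rangle_{g_a}$ with $\sum_a|\mu_a|=m$. Moreover, $A_{g,1}=\pm\langle(1),1\rangle_{g/2}$.
\end{prop}

\begin{proof}
We fix $n$ and compute the coefficient of $q^n$.

\emph{Step 1: the moduli space.} Let $K$ be the stack of transversal twisted stable maps to expansions of the fibers of $\X$, in the sense of Abramovich and Fantechi \cite{af}. We take genus $g$, degree $m$ over each component of the base, and intersection number $n-m$ with $B$. The two double curves are expanded independently. Each double curve of an expansion is twisted by the least common multiple of the contact orders along it. Let $\fT\to\Delta$ be the stack of twisted expansions, which is smooth. There is a real morphism
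\[
\phi:K\to\C\times\fT\times\overline\fT
\]
with a perfect obstruction theory, and the real locus of its target is $\R\times\fT$.

Although $\X$ is not projective, $K$ is proper over $\C\times\Delta^2$. Indeed, the expansions of $\X$ are pulled back from those of the projective family $\mathcal P$. Lifting an ordinary stable map to $K$ therefore involves only its projection to $\mathcal P$, and the argument of \cite[\S3]{af} shows that $K$ is proper over the stack of ordinary stable maps. For the latter we need an area bound. Transport a K\"ahler form from the projective family $z=0$, choosing its class to be a combination of $B$ and of classes from $\mathcal P$. It stays positive on the elliptic fibers. After adding a large multiple of a K\"ahler form of $\mathcal P$, it tames the fibers of $\X$ for $z$ in any given compact set. So Gromov's theorem applies.

\emph{Step 2: the orientation.} The morphism $\phi$ factors through the stack $\fB$ obtained by forgetting the map (see \cite{amw}). An object of $\fB$ consists of $z$, the expansions, the twisted curve $C$, the assignment of components of $C$ to components of the target, and the identification of the smoothing parameter of each node lying over a double curve with that of the double curve. The stack $\fB$ is smooth over $\C\times\fT\times\overline\fT$, and equals $\fM_g\times\C\times\Delta^2$ where $s_1s_2\ne0$. The virtual tangent complex of $K$ over $\fB$ is $R\Gamma(C,f^*T^{\log})$.

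Since $\R C=\emptyset$, the determinant of this complex is canonically oriented by \S\ref{orient}. Where $s\ne0$, the line $\det T\fB\otimes\det\EE$ is oriented by $\fo_g$ and the coordinates $(z,s)\in\R\times\Delta$. The locus $s=0$ has real codimension $2$ in $\R\fB$, so this orientation extends uniquely. For $s\neq0$, these are the orientations which appear in \eqref{excess} for the threefold $\bigcup_zX_{z,s}$.

\emph{Step 3: the smooth fibers.} Suppose that $K$ has a point over $(z,0,0)$. A curve in $E\times\PP^1$ cuts linearly equivalent divisors on the two ends. So translation by $iz$ identifies two line bundles of degree $m$ on $E$, one restricted from $R$ and one from $\overline R$. This leaves countably many values of $z$. Choose a real number $z_0$ which is not one of them, and let $I=(z_0,z_0+\varpi)$. By properness, there is no curve near the ends of $I$ when $s$ is small. Hence
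\[
\nu(s)=\deg\big(\eu(\R\EE^\vee)\cap\phi^![I\times\fT_s]\big)
\]
is independent of $s$ near $0$, where $[\fT_s]$ is the cycle of the fiber of $\fT\to\Delta$.

Let $s>0$ be small. By \eqref{period}, for each $d\in L^-$ with $d\cdot F=m$, the function $p_d$ has a single zero $z(d)$. It is real and simple, with $\varepsilon=1$. The class $d$ is positive on a K\"ahler class, since we may add a large multiple of $F$ to any such class. By \eqref{excess}, $\nu(s)$ is the sum of the $N_g(c_0,d)$ over those $d$ with $d\cdot W=n$ and $z(d)\in I$. The sign $(-1)^{h(d)}$ does not appear because of Lemma \ref{vanish}(ii).

Only classes in $V^\perp$ carry curves. Indeed, as $s\to0$ the curves converge to curves in some $X_{z,0}$. These have zero intersection number with the tori of $V$, which are null-homologous in the middle component. Moreover $z(d+\alpha)=z(d)\mp\varpi_s/m$. We may replace $I$ by $[z_0,z_0+\varpi_s)$, and this interval contains $z(d+j\alpha)$ for exactly $m$ consecutive values of $j$. So $\nu(s)$ is the coefficient of $q^n$ in $A_{g,m}$.

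\emph{Step 4: the central fiber.} We use three facts from \cite[\S5]{af}.
\begin{itemize}
\item The cycle $[\fT_0]$ is the image of $\sum_r r\,[\fT^r]$ under a finite map. Here $\fT^r$ is the smooth stack of expansions with a chosen double curve, twisted to order $r$.
\item Number the $\ell$ nodes lying over this double curve, and let $\mu_1,\dots,\mu_\ell$ be their contact orders. Cutting along them is a proper \'etale map of degree $\prod\mu_j/r$ onto a fiber product, over $E^\ell$, of stacks of relative maps.
\item The obstruction theory is compatible with those of the two factors and of the diagonal of $E^\ell$.
\end{itemize}
We apply the first fact once, on $\R\times\fT$, using Proposition \ref{formal}(i). Over $\R\times\fT^r=\R(\C\times\fT^r\times\overline{\fT^r})$, a real map comes with two conjugate double curves. They cut $C$ into three possibly disconnected curves $C_+$, $C_0$ and $C_-=\overline{C}_+$, mapping to expansions of $R$, $E\times\PP^1$ and $\overline R$. Let $K_+$, $K_0$ and $\overline K_+$ be the corresponding stacks of relative maps, with $z$ included in the data of $K_0$. Give conjugate nodes the same number. Then
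\[
\R\big(K_+\times_{E^\ell}K_0\times_{E^\ell}\overline K_+\big)=K_+\times_{E^\ell}\R K_0 .
\]
The last two facts are local along a double curve, so they hold for both cuts. The two \'etale maps are exchanged by the involution. A real lift through both is thus the same as a lift through the first, and the degree on real loci is $\prod\mu_j/r$. Proposition \ref{formal}(ii) and (iv) give
\begin{equation}\label{split}
\nu(0)=\sum\frac{\prod\mu_j}{\ell!}\,\deg\Big(\eu(\R\EE^\vee)\cap\mathrm{diag}_{E^\ell}^!\big([K_+]^\vir\times[\R K_0]^\vir\big)\Big).
\end{equation}
The sum is over the discrete data of $C_+$ and $C_0$, and the degrees are taken with the orientation of Step 2.

The bundle $\R\EE^\vee$ is an extension of $\EE_+^\vee\oplus\R\EE_0^\vee$ by a trivial bundle, where $\EE_+$ and $\EE_0$ are the Hodge bundles of $C_+$ and $C_0$. The rank of the trivial bundle is the first Betti number of the graph whose vertices are the connected components of $C_+,C_0,C_-$ and whose edges are the $2\ell$ nodes. So only trees contribute to \eqref{split}, with integrand $c_{\mathrm{top}}(\EE_+^\vee)\,\eu(\R\EE_0^\vee)$.

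\emph{Step 5: the signs.} Let $\Gamma$ be the topological type of $C_+$. It consists of the genera $g_a$ of the connected components, the distribution of the numbered nodes among them, and the contact orders. It does not include the homology classes $\beta_a$ of the components. We claim that the orientation in \eqref{split} is the product of the complex orientations attached to $K_+$, $\EE_+$ and $E^\ell$ with an orientation of $\det T^\vir K_0\otimes\det\EE_0$ over $\R K_0$ which depends only on $\Gamma$.

We check this on the two factors of Step 2. On the real locus of the split stratum of $\fB$ of type $\Gamma$, forgetting $C_\pm$ and their expansions is a submersion onto the real locus of the analogous stack for $C_0$. Its fibers are complex. They are also connected: a dense open part is, up to a finite gerbe, a torus bundle over a product of moduli stacks of smooth pointed curves, where the torus records the identifications of smoothing parameters. So the orientation of $\det T\fB\otimes\det\EE$ has the required form. It is invariant under translation of $z$, and $\fB$ does not involve the $\beta_a$.

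For the other factor, the real part of $R\Gamma(C,f^*T^{\log})$ is an extension of that of $R\Gamma(C_0,f^*T^{\log})$ by $R\Gamma(C_+,f^*T^{\log}(-\text{nodes}))$. The canonical real trivialization on $C$ restricts to the canonical one on $C_0$ and to a complex one on $C_+$. Complex orientations are preserved when complex linear operators are deformed. So the sign is the same as for the trivial bundle, and depends only on the topological types of the curves. This proves the claim.

\emph{Step 6: the middle component.} If $C_0$ has positive degree over $E$, the pullback of $dx/y$ is a nowhere vanishing section of $\R\EE_0$, and the term vanishes. So we may restrict $K_0$ to degree zero over $E$. Then
\[
n=\sum_a\beta_a\cdot(2B+F),
\]
and $K_0$ no longer depends on $n$ or on the $\beta_a$. By periodicity, we may let $z$ range over the circle $\R/\varpi\Z$, which makes $\R K_0$ compact. For each $\Gamma$, let $\Theta_\Gamma\in H^*(E^\ell,\Q)$ be Poincar\'e dual to
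\[
\frac{\prod\mu_j}{\ell!}\,\ev_*\big(\eu(\R\EE_0^\vee)\cap[\R K_0]^\vir\big),
\]
where we keep the curves $C_0$ which complete $\Gamma$ to a tree of total genus $g$, with the orientation of Step 5. Summing \eqref{split} over $n$, we find
\[
A_{g,m}=\sum_\Gamma\sum_{(\beta_a)}q^{\sum\beta_a\cdot(2B+F)}\int_{[K_+]^\vir}c_{\mathrm{top}}(\EE_+^\vee)\,\ev^*\Theta_\Gamma .
\]
There are finitely many $\Gamma$, and every component of $C_+$ has positive degree over the base because $C$ is connected. Disconnected relative invariants are products of connected ones \cite[\S4]{af}. The K\"unneth decomposition of $\Theta_\Gamma$ now gives the first assertion.

Let $m=1$, so that $\ell=1$ and $C_0$ is connected, say of genus $g_0$. Since $C_0\to E$ is constant, the obstruction theory of $K_0$ has the excess bundle $\EE_0^\vee\otimes TE$. By Proposition \ref{formal}(iii), the term contains the factor $\eu(\R\EE_0^\vee)^2=\pm c_{g_0}(\EE_0)$. On the real locus $\EE_0\cong\EE_0^\vee$, so Mumford's relation $c(\EE_0)c(\EE_0^\vee)=1$ forces $c(\EE_0)=1$ rationally. Thus only $g_0=0$ contributes, and $C_+$ has genus $g/2$. Then $\R K_0$ is the unobstructed space of real constant sections,
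\[
\{(x,z)\in E\times\R/\varpi\Z\ :\ \bar x-x=iz\},
\]
which the evaluation maps diffeomorphically onto $E$. Hence $\Theta_\Gamma=\pm1$.
\end{proof}

We now fix $\fo_g$ by requiring that $A_{g,1}=\langle(1),1\rangle_{g/2}$.

\subsection{Modularity -- Proof of Theorem \ref{th}}

Let $\mathcal Q$ be the union, over odd $k$, of the spaces $\eta^{-12k}\C[G_2,G_4,G_6]$. Its elements are Laurent series in odd powers of $q$. By Proposition \ref{degen} and \eqref{OP}, we have $A_{g,m}\in\mathcal Q$. We refer to \cite{kz} for the standard facts on quasimodular forms used below.

\begin{lemma}\label{hecke}
Let $m$ be odd and let $\psi=\sum b(n)q^n\in\mathcal Q$.
\begin{enumerate}
\item[(i)] If $\psi$ has weight $w$, then $T_m\psi=\sum_{k\mid m}k^{w-1}\sum_nb(mn/k)\,q^{kn}$ lies in $\mathcal Q$.
\item[(ii)] If $m>1$ and $\psi$ is a series in $q^m$, then $\psi=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
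(i) We have
\[
T_m\psi(\tau)=m^{w-1}\sum_{kl=m}\ \sum_{0\le j<l}l^{-w}\,\psi\Big(\frac{k\tau+2j}l\Big).
\]
The matrices $\left(\begin{smallmatrix}k&2j\\0&l\end{smallmatrix}\right)$ represent the left cosets of $SL_2(\Z)$ in the integral matrices of determinant $m$, and they are congruent to the identity modulo $2$. The character of $\eta^{12}$ factors through $SL_2(\Z/2)$. So the same sum, applied to the almost holomorphic completion of $\psi$, is modular of weight $w$ with this character. After multiplication by a large odd power of $\eta^{12}$, its holomorphic part $T_m\psi$ lies in $\C[G_2,G_4,G_6]$.

(ii) We have $\psi(\tau+1/m)=-\psi(\tau)$. Suppose that $\psi\ne0$, and write $\psi=\sum f_{w,j}G_2^j$ with $f_{w,j}$ weakly holomorphic modular of weight $w$. The functions $f_{w,j}(\tau+1/m)$ and $G_2(\tau+1/m)-G_2(\tau)$ are modular for a subgroup of finite index. Now $G_2$ is transcendental over the ring of modular forms of this subgroup, and forms of distinct weights are linearly independent. So a non-zero coefficient $f=f_{w,j}$ with $j$ maximal satisfies $f(\tau+1/m)=-f(\tau)$.

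The function $(\operatorname{Im}\tau)^{w/2}|f|$ is then invariant under $SL_2(\Z)$ and under $\tau\mapsto-1/(\tau+1/m)$. The latter is elliptic, and has infinite order because its trace $1/m$ is not an algebraic integer. By continuity, the function is invariant under all rotations about the fixed point $\tau_0$, and hence also about $\tau_0+1$. These rotations generate $PSL_2(\R)$, so the function is constant. But it tends to $0$ or $\infty$ at the cusp, since the order of $f$ in $q$ is odd. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th}]
Let $\widetilde N_g(c,d)$ be the right side of \eqref{formula}, and let $\widetilde A_{g,m}$ be the series defined like $A_{g,m}$ from $\widetilde N_g$. We first check that $\widetilde N_g$ has the properties which we proved for $N_g$.

It satisfies Lemma \ref{vanish}, because $\Phi_{g,h}=0$ for $h<0$ and $\Phi_0$ is a series in $q^2$. Next, Gauss's identity gives
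\[
\frac{\Phi_{e+2}}{\Phi_e}=\prod_{r\ge1}\frac{1-q^r}{1+q^r}=\sum_{j\in\Z}(-1)^jq^{j^2}.
\]
If $S$ is a root orthogonal to $d$, then $(d+jS)\cdot S=-2j$. So an odd integer divides $d+jS$ if and only if it divides both $d$ and $j$. It follows that $\widetilde N_g$ satisfies Proposition \ref{wall}.

By \eqref{MPT} and the choice of $\fo_g$, we have
\[
\widetilde A_{g,1}=G_4\sum_h\Phi_{g,h}(0)\,q^{h-1}=A_{g,1},
\]
which has weight $g-2$ by \eqref{weight}. Write it as $\sum b(n)q^n$. An integer $k$ divides $mW+nF+\gamma+j\alpha$ if and only if it divides $m$, $n$, $\gamma$ and $j$, and there are then $m/k$ values of $j$ modulo $m$. Hence
\begin{equation}\label{predicted}
\widetilde A_{g,m}=\sum_{k\mid m}\frac mk\,k^{g-2}\sum_nb(mn/k)\,q^{kn}=m\,T_mA_{g,1}\in\mathcal Q .
\end{equation}

Put $D=N_g-\widetilde N_g$, and suppose that $D(c,d)\ne0$ for some pair. Among these pairs, choose one for which the largest odd divisor $m$ of $d$ is minimal, and then for which $\max(d^2,-1)$ is minimal. Write $d=kd_0$ with $k>0$ and $d_0$ primitive, and let $d_0^2=2n_0$. By Lemma \ref{vanish}(i), $n_0\ge-1$.

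We claim that $D(c',kd_0')=D(c,d)$ whenever $(c',d_0')$ is related to $(c,d_0)$. By Proposition \ref{wall}, it suffices to show that $D$ vanishes on $kd_0'+jS$, for any involution, when $S$ is a root orthogonal to $d_0'$ and $j\ne0$. The odd divisors of this class divide $m$, and its square is smaller than $d^2$. If $n_0\ge0$ we conclude by minimality. If $n_0=-1$, the class has negative square, and it is not a multiple of a root $x$. Otherwise $(x\cdot d_0')^2+(x\cdot S)^2=4$ would be a sum of two non-zero squares. So Lemma \ref{vanish}(i) applies, and the claim is proved.

By Lemma \ref{connect} we may therefore assume that $c$ is free. Lemma \ref{vanish}(ii) then shows that $k$ and $n_0$ are odd, so $k=m$. By Lemma \ref{connect} again, we may assume that $(c,d_0)=(c_0,W+n_0F)$.

The divisibility of every class appearing in $A_{g,m}$ divides $m$. By the minimality of $m$, only the classes divisible by $m$ contribute to the difference, so
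\[
A_{g,m}-\widetilde A_{g,m}=\sum_{n,\gamma}D\big(c_0,\,m(W+nF+\gamma)\big)\,q^{mn}.
\]
This series is zero. We have already seen it for $m=1$, and for $m>1$ it follows from \eqref{predicted} and Lemma \ref{hecke}(ii). Now consider its coefficient of $q^{mn_0}$. The classes with $\gamma\ne0$ have square smaller than $d^2$. So $D$ vanishes on them, by minimality if $n_0>0$ and by Lemma \ref{vanish}(i) if $n_0=-1$. The coefficient is therefore $D(c,d)\neq0$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{af} D. Abramovich and B. Fantechi. Orbifold techniques in degeneration formulas. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 16, 2016.

\bibitem{amw} D. Abramovich, S. Marcus, and J. Wise. Comparison theorems for Gromov--Witten invariants of smooth pairs and of degenerations. \emph{Ann. Inst. Fourier}, 64, 2014.

\bibitem{bb} Y. Bae and T.-H. B\"ulles. Curves on $K3$ surfaces in divisibility two. arXiv:2006.00862.

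\bibitem{bf} K. Behrend and B. Fantechi. The intrinsic normal cone. \emph{Invent. Math.}, 128, 1997.

\bibitem{bru} E. Brugall\'e. Surgery of real symplectic fourfolds and Welschinger invariants. \emph{J. Singul.}, 17, 2018.

\bibitem{br} D. Burns and M. Rapoport. On the Torelli problem for k\"ahlerian $K3$ surfaces. \emph{Ann. Sci. \'Ecole Norm. Sup. (4)}, 8, 1975.

\bibitem{cre0} R. Cr\'etois. Automorphismes r\'eels d'un fibr\'e et op\'erateurs de Cauchy--Riemann. \emph{Math. Z.}, 275, 2013.

\bibitem{cre} R. Cr\'etois. Counting real rational curves on real symplectic $4$-manifolds with vanishing first Chern class. arXiv preprint, 2015.

\bibitem{dik} A. Degtyarev, I. Itenberg, and V. Kharlamov. \emph{Real Enriques surfaces}. Lecture Notes in Math. 1746, Springer, 2000.

\bibitem{gi} P. Georgieva and E.-N. Ionel. A Klein TQFT: the local real Gromov--Witten theory of curves. \emph{Adv. Math.}, 391, 2021.

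\bibitem{gi2} P. Georgieva and E.-N. Ionel. Splitting formulas for the local real Gromov--Witten invariants. \emph{J. Symplectic Geom.}, 20, 2022.

\bibitem{gz} P. Georgieva and A. Zinger. Real Gromov--Witten theory in all genera and real enumerative geometry: construction. \emph{Ann. of Math. (2)}, 188, 2018.

\bibitem{ghs} V. Gritsenko, K. Hulek, and G. K. Sankaran. Abelianisation of orthogonal groups and the fundamental group of modular varieties. \emph{J. Algebra}, 322, 2009.

\bibitem{joh} D. Johnson. Spin structures and quadratic forms on surfaces. \emph{J. London Math. Soc. (2)}, 22, 1980.

\bibitem{kz} M. Kaneko and D. Zagier. A generalized Jacobi theta function and quasimodular forms. In \emph{The moduli space of curves}, Progr. Math. 129, Birkh\"auser, 1995.

\bibitem{kkv} S. Katz, A. Klemm, and C. Vafa. M-theory, topological strings and spinning black holes. \emph{Adv. Theor. Math. Phys.}, 3, 1999.

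\bibitem{khan} A. A. Khan. Intersection theory on derived stacks. arXiv:1909.01332.

\bibitem{kr} V. Kharlamov and R. R\u asdeaconu. Counting real rational curves on $K3$ surfaces. \emph{Int. Math. Res. Not.}, 2015.

\bibitem{kkp} B. Kim, A. Kresch, and T. Pantev. Functoriality in intersection theory and a conjecture of Cox, Katz, and Lee. \emph{J. Pure Appl. Algebra}, 179, 2003.

\bibitem{kmps} A. Klemm, D. Maulik, R. Pandharipande, and E. Scheidegger. Noether--Lefschetz theory and the Yau--Zaslow conjecture. \emph{J. Amer. Math. Soc.}, 23, 2010.

\bibitem{man} C. Manolache. Virtual pull-backs. \emph{J. Algebraic Geom.}, 21, 2012.

\bibitem{mp} D. Maulik and R. Pandharipande. Gromov--Witten theory and Noether--Lefschetz theory. In \emph{A celebration of algebraic geometry}, Clay Math. Proc. 18, 2013.

\bibitem{mpt} D. Maulik, R. Pandharipande, and R. P. Thomas. Curves on $K3$ surfaces and modular forms. \emph{J. Topol.}, 3, 2010.

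\bibitem{nik} V. V. Nikulin. Integral symmetric bilinear forms and some of their applications. \emph{Math. USSR Izv.}, 14, 1980.

\bibitem{obe} G. Oberdieck. Curve counting on the Enriques surface and the Klemm--Mari\~no formula. arXiv:2305.11115.

\bibitem{op} G. Oberdieck and A. Pixton. Gromov--Witten theory of elliptic fibrations: Jacobi forms and holomorphic anomaly equations. \emph{Geom. Topol.}, 23, 2019. Numbering as in arXiv:1709.01481.

\bibitem{pt} R. Pandharipande and R. P. Thomas. The Katz--Klemm--Vafa conjecture for $K3$ surfaces. \emph{Forum Math. Pi}, 4, 2016.

\bibitem{par} J. Pardon. Universally counting curves in Calabi--Yau threefolds. arXiv:2308.02948.

\bibitem{shi} G. Shimura. \emph{Introduction to the arithmetic theory of automorphic functions}. Princeton University Press, 1971.

\bibitem{wal} J. Walcher. Evidence for tadpole cancellation in the topological string. \emph{Commun. Number Theory Phys.}, 3, 2009.

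\bibitem{wel} J.-Y. Welschinger. Invariants of real symplectic $4$-manifolds and lower bounds in real enumerative geometry. \emph{Invent. Math.}, 162, 2005.

\end{thebibliography}
\end{document}
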